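\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\CP{{\mathbb{CP}}}
\def\WCP{{\mathbb{WCP}}}
\def\ep{\epsilon}
\def\w{\wedge}
\def\bs{\mathbf{s}}
\def\bb{\mathbf{b}}
\def\bk{\mathbf{k}}
\def\be{\mathbf{e}}
\def\bE{\mathbf{E}}
\def\bF{\mathbf{F}}
\def\bbeta{\boldsymbol{\beta}}
\def\bgam{\boldsymbol{\gamma}}
\def\cU{{\cal U}}
\def\cW{{\cal W}}
\def\cS{{\cal S}}
\def\cB{{\cal B}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\large\bf Explicit Metrics With $G_2$ Holonomy on the Acharya--Witten Cones}

\vspace{15pt}
\underline{ABSTRACT}
\end{center}

We construct metrics of holonomy $G_2$ on the cones over the weighted projective spaces $\WCP^3_{p,p,q,q}$, for all $p$ and $q$. Acharya and Witten conjectured in 2001 that such metrics exist, and proposed them as the basic source of chiral fermions in M-theory. The metrics are given in closed form. The base of each cone is a nearly K\"ahler orbifold of cohomogeneity two under $SU(2)\times U(1)$, smooth except for singularities of types $A_{p-1}$ and $A_{q-1}$ along two disjoint 2-spheres. All of them belong to one algebraic family with a real parameter. At $p=q=1$ it contains the squashed $\CP^3$ that appears at infinity in the Spin(7) metrics of Cveti\v{c}, Gibbons, L\"u and Pope. We also compute the volumes.

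\section{Introduction}

The cones of holonomy $G_2$ in the literature come from a short list of sources. The base of such a cone is a strict nearly K\"ahler space of dimension six \cite{bar}. The homogeneous bases are $\CP^3$, $SU(3)/T^2$ and $S^3\times S^3$ \cite{brysal,gibpagpop}. If orbifolds are allowed, one can also use the twistor space of a self-dual Einstein orbifold of positive scalar curvature, such as those of \cite{galaw}. Foscolo and Haskins found two more smooth bases, which are not known in closed form \cite{foshas}. These cones model both the isolated singularities of $G_2$ spaces and the ends of asymptotically locally conical (ALC) Spin(7) manifolds \cite{cglp,foscolo}.

The first ALC Spin(7) metrics were found by Cveti\v{c}, Gibbons, L\"u and Pope \cite{cglp}. Their metric ${\mathbb A}_8$ is complete on $\R^8=\C^4$. At large distance it approaches a circle bundle over the cone $\C^4/U(1)$, which carries the $G_2$ metric
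\begin{equation}
ds_7^2=dr^2+r^2\,(R_1^2+R_2^2)+\tfrac12 r^2\,P_a^2\,.\label{squashed}
\end{equation}
Here $P_a^2$ is the unit $S^4$ and $R_1^2+R_2^2$ is the metric on the twistor fibre, so the base is the squashed $\CP^3$. The circle acts on $\C^4$ with equal weights.

It is natural to ask what happens for unequal weights. For positive integers $p$ and $q$, let
\begin{equation}
\Gamma_{p,q}=\{(t_1,t_2)\in U(1)^2:\ t_1^q=t_2^p\}\,,\qquad \Sigma_{p,q}=S^7/\Gamma_{p,q}\,,\label{sigmapq}
\end{equation}
where $t_1$ and $t_2$ multiply the two summands of $\C^2\oplus\C^2$. If $p$ and $q$ are coprime then $\Sigma_{p,q}=\WCP^3_{p,p,q,q}$, and in general it is a cyclic quotient of such a space. The cone over $\Sigma_{p,q}$ is the topological M-theory lift of $p$ D6-branes meeting $q$ D6-branes at a point \cite{atiwit}. Acharya and Witten argued from heterotic duality that it should admit a conical $G_2$ metric, on which M-theory has gauge group $SU(p)\times SU(q)$ and a chiral multiplet in the bifundamental representation \cite{achwit}. For $p=q$ the metric is a quotient of (\ref{squashed}). For $p\neq q$ we know of no construction in the literature. The closest work is that of Acharya, Bryant and Salamon \cite{abs}, who analysed (\ref{squashed}) in detail with a view to treating other weights.

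In this paper we prove the conjecture for all $p$ and $q$. We write down a 2-form on a 7-sphere in $\C^4$ that depends algebraically on a parameter $\ep$, with $3\ep^2<1$. When
\begin{equation}
\frac{\ep\sqrt{1+\ep^2}}{1-\ep^2}=\frac{q-p}{q+p}\,,\label{eppq}
\end{equation}
it descends to the fundamental form of a nearly K\"ahler structure on $\Sigma_{p,q}$, and the cone has holonomy exactly $G_2$. The left-hand side of (\ref{eppq}) increases from $-1$ to $1$ over the range of $\ep$, so every pair $(p,q)$ occurs. The formulae are (\ref{data}) and (\ref{omega}), and the final statement is Theorem \ref{main}.

We use the description of $\C^4/U(1)^2$ by a pair of vectors in $\R^3$, and its $SO(3)$ symmetry, from \cite{abs}. Our reduction of the nearly K\"ahler equations is similar in spirit to the torus reductions of \cite{mornag,russwa}. The local theory of cohomogeneity two nearly K\"ahler metrics was developed by Madnick \cite{madnick}. We do not address uniqueness, nor whether complete Spin(7) metrics on $\R^8$ approach the new cones as ${\mathbb A}_8$ approaches (\ref{squashed}).

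\section{Ansatz and first-order equations for nearly K\"ahler metrics}

A nearly K\"ahler structure is an $SU(3)$-structure $(\omega,\psi_++i\psi_-)$ with
\begin{equation}
d\omega=3\psi_+\,,\qquad d\psi_-=-2\,\omega\w\omega\,.\label{nk}
\end{equation}
These equations say that the 3-form $r^2dr\w\omega+r^3\psi_+$ on the cone is closed and coclosed.

We work on $SO(3)\times\Pi\times\R$, where $\Pi$ is a surface. Let $\theta$ be the differential of the last coordinate. Let $\sigma_i$ be left-invariant 1-forms on $SO(3)$, with $d\sigma_1=-\sigma_2\w\sigma_3$ and cyclically. We call a form \emph{even} if it is built from $\sigma_3$ and forms on $\Pi$, and write $\iota$ for contraction with the vector dual to $\sigma_3$.

Vectors in $\R^3$ are printed in bold. They are split into a plane vector and a scalar, as in $\bbeta=(\beta,\beta_3)$. We put $\be=(0,0,1)$ and $J=\be\times{}$. For plane vectors, $a\times k$ is the scalar $Ja\cdot k$. Products of vector-valued forms include the wedge product. For a triple of 1-forms we write $\hat\bbeta=(\beta_2\w\beta_3,\beta_3\w\beta_1,\beta_1\w\beta_2)$ and $\beta_{123}=\beta_1\w\beta_2\w\beta_3$.

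On even forms, let $\nabla$ be the exterior derivative computed as though $\sigma_3$ were closed, plus $\sigma_3\w J$ when the form is vector-valued. It obeys the Leibniz rule for scalar and vector products, and
\begin{equation}
\nabla^2=0\,,\qquad \iota\nabla+\nabla\iota=J\,.\label{cartan}
\end{equation}

Put $\sigma=(\sigma_1,\sigma_2)$ and $\bs=(\sigma,\theta)$. Let $\bbeta$ be a basis of even 1-forms, and let $S$ be a positive symmetric $3\times3$ matrix of functions on $\Pi$. Write $D=\det S$ and $\bgam=S\bbeta$. Our ansatz is
\begin{align}
ds_6^2&=D\,\bs\cdot S^{-1}\bs+D^{-1}\bbeta\cdot S\bbeta\,,& \omega&=\bs\cdot\bbeta\,,\nonumber\\
\psi_+&=D\,s_{123}-D^{-1}\bs\cdot\hat\bgam\,,& \psi_-&=\hat\bs\cdot\bgam-D^{-1}\beta_{123}\,.\label{ansatz}
\end{align}
This is the $SU(3)$-structure with unitary coframe $L\bs+iL^{-1}\bbeta$, where $L=(DS^{-1})^{1/2}$. The structure equations give
\[
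d\omega=-\bs\cdot\nabla\bbeta+(\iota\beta_3)\,s_{123}\,,\qquad
d\psi_-=\hat\bs\cdot\nabla\bgam+D^{-1}\sigma_1\w\sigma_2\w\iota\beta_{123}\,,
\]
and $\omega\w\omega=-2\,\hat\bs\cdot\hat\bbeta$. Since $\gamma_{123}=D\beta_{123}$, the equations (\ref{nk}) are equivalent to $\iota\beta_3=3D$ together with the vanishing of
\begin{equation}
\bE=\nabla\bbeta-3D^{-1}\hat\bgam\,,\qquad \bF=\nabla\bgam-4\hat\bbeta+D^{-2}\be\,\iota\gamma_{123}\,.\label{EF}
\end{equation}

Solutions can be produced from a smaller set of data. On $\Pi$, take functions $\tau$ and $D>0$, plane-vector functions $a$ and $k$, and plane-vector 1-forms $\eta$ and $Z$. Take also an even 1-form $\beta_3$ with $\iota\beta_3=3D$. Define
\begin{equation}
\begin{gathered}
\beta=\nabla a+\eta\,,\qquad M=D^2\,,\qquad n=|k|^2-M\,,\qquad N=a\times k+3D\tau\,,\\
T=\eta_1\otimes Z_1+\eta_2\otimes Z_2+\tfrac34\,dD\otimes d\tau\,.
\end{gathered}\label{defs}
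\end{equation}
Assume that $a\cdot k\neq0$, $N>0$ and $Z_1\w Z_2\neq0$, and that
\begin{align}
&Z=3D\beta-Ja\,\beta_3\,,\tag{A}\\
&4\,a\cdot Z=3D\,d\tau\,,\tag{B}\\
&8\,k\times Z=dn\,,\tag{C}\\
&k\times\eta=-3\tau\,dD\,,\tag{D}\\
&(n+2M)\,d\tau-\tfrac12\tau\,dn+2|a|^2dM-2M\,d|a|^2=2\,d(N^2)\,,\tag{E}\\
&T\ \hbox{is symmetric, and at each point is positive on some vector.}\tag{F}
\end{align}
We shall construct $\bgam$ and $S$ from these data and show that $\bE=\bF=0$.

By (A) we have
\begin{equation}
Z_1\w Z_2=3D\,\iota\beta_{123}\,,\label{ZZ}
\end{equation}
so $\bbeta$ is a basis. By (A) and (B), $4a\cdot\beta=d\tau$. Set $\gamma=4Z-J\nabla k$. Then (C) gives $k\times\gamma=-D\,dD$. Hence by (D) there is a unique even 1-form $\gamma_3$ with
\[
k\,\gamma_3=\tau\gamma-\tfrac13D\,\eta\,.
\]
The contractions $\bb=\iota\bbeta=(Ja,3D)$ and $\bk=\iota\bgam=(k,\tau)$ satisfy $\bb\cdot\bk=N$, and
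\begin{equation}
\bk\times\bgam=\tfrac13D\,(J\eta,\,-3\,dD)\,,\qquad \bb\times\bbeta=(JZ,\,-\tfrac14d\tau)\,.\label{cross}
\end{equation}
On the other hand, (\ref{cartan}) gives $\iota\nabla\bbeta=(J\eta,-3\,dD)$ and $\iota\nabla\bgam=(4JZ,-d\tau)$. Therefore $\iota\bE=\iota\bF=0$.

Next we show that $\bbeta\cdot\bgam=0$. Plane vector algebra and the relations above give
\begin{align*}
(a\cdot k)\,a\times\gamma&=(a\times k)\,a\cdot\gamma-|a|^2D\,dD\,,&
(a\cdot k)\,\gamma_3&=\tau\,a\cdot\gamma-\tfrac13D\,a\cdot\eta\,,\\
(a\cdot k)\,k\cdot\beta&=(a\times k)\,k\times\beta+\tfrac14|k|^2d\tau\,,&
(a\cdot k)\,\beta_3&=3D\,k\times\beta-\tfrac18dn\,,
\end{align*}
as well as $a\cdot\gamma-k\times\beta=dN$ and $a\cdot\eta=\frac14d\tau-\frac12d|a|^2$. It follows that $4(a\cdot k)(\bk\cdot\bbeta-\bb\cdot\bgam)$ is the difference of the two sides of (E). So $\bk\cdot\bbeta=\bb\cdot\bgam$. Lagrange's identity, applied to the two vectors in (\ref{cross}), now reads
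\begin{equation}
N\sum_i\gamma_i\otimes\beta_i=\tfrac13D\,T+(\bb\cdot\bgam)\otimes(\bb\cdot\bgam)\,.\label{lagrange}
\end{equation}
By (F) this tensor is symmetric. Thus $\bbeta\cdot\bgam=0$, and $\bgam=S\bbeta$ with $S$ symmetric.

The relation $\bbeta\cdot\bgam=0$ implies $\hat\bbeta\times\bgam=\hat\bgam\times\bbeta=0$. Consequently
\[
\nabla\hat\bbeta=\bE\times\bbeta\,,\qquad
\nabla\hat\bgam=\bF\times\bgam-D^{-2}J\bk\,\gamma_{123}\,.
\]
From $k\times\gamma=-D\,dD$ we also have $D\,dD\w\hat\bgam=-J\bk\,\gamma_{123}$. Hence $\nabla\bE=-3D^{-1}\bF\times\bgam$ and $\nabla\bF=-4\,\bE\times\bbeta$. Contracting with $\iota$ and using (\ref{cartan}), we obtain the algebraic equations
\[
J\bE=-3D^{-1}\,\bF\times\bk\,,\qquad J\bF=-4\,\bE\times\bb\,.
\]
Their third components say that $F$ is proportional to $k$, and $E$ to $Ja$. Their plane components say that
\[
E=-3D^{-1}(F_3k-\tau F)\,,\qquad F=-4E_3\,Ja+12D\,E\,.
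\]
The vectors $k$ and $Ja$ are independent, because $a\cdot k\neq0$. So $E=0$, then $F=0$ and $E_3=0$, and finally $F_3=0$.

With $\bE=\bF=0$, applying $\nabla$ to $\bbeta\cdot\bgam=0$ gives $12D^{-1}\gamma_{123}-12\beta_{123}=0$. Thus $\det S=D>0$. Since $\iota(\bb\cdot\bgam)=N>0$, equation (\ref{lagrange}) shows that $\det T>0$. By (F) the tensor $T$ is then positive definite, and so is $S$. We have proved

\begin{prop}\label{reduction}
Suppose that $a\cdot k\neq0$, $N>0$, $Z_1\w Z_2\neq0$, and that {\rm(A)--(F)} hold. Then $\omega=\sigma\cdot(\nabla a+\eta)+\theta\w\beta_3$ is the fundamental form of a nearly K\"ahler structure, which is given by (\ref{ansatz}).
\end{prop}

\section{Solution of the first-order equations}

\subsection{Coordinates on the 7-sphere}

Let $(z_1,z_2)\in\C^2\oplus\C^2$, with $SU(2)$ acting diagonally. The Hermitian product is antilinear in its first argument. To $z=(z',z'')$ we attach the vector $(|z'|^2-|z''|^2,\ 2\,{\rm Re}\,\bar z'z'',\ 2\,{\rm Im}\,\bar z'z'')$ in $\R^3$. Let $u_i$ be the vector attached to $z_i$, and define
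\begin{gather*}
U=u_1+u_2\,,\qquad W=u_1-u_2\,,\qquad \varrho=|z_1|^2+|z_2|^2\,,\qquad v=|z_1|^2-|z_2|^2\,,\\
f=4|\langle z_1,z_2\rangle|^2\,,\qquad P=4|\det(z_1,z_2)|^2\,,\qquad V=\varrho\,U-vW\,.
\end{gather*}
These satisfy
\[
\varrho^2=v^2+f+P\,,\qquad |U|^2=v^2+f\,,\qquad |W|^2=v^2+P\,,\qquad U\cdot W=\varrho v\,.
\]
The functions $v$, $f$, $P$ separate the orbits of $SU(2)\times U(1)^2$.

Fix $\ep$ with $3\ep^2<1$, and put
\[
j=\sqrt{1+\ep^2}\,,\qquad \alpha=1-\ep^2\,,\qquad c=1-3\ep^2\,.
\]
Instead of the round sphere we use the hypersurface
\begin{equation}
S^7_\ep=\{\varrho^2+2\ep v+\ep^2f=1\}\,.\label{sphere}
\end{equation}
Every ray from the origin meets it once, transversally, so it is equivariantly diffeomorphic to $S^7$. With $w=v+\ep$, on $S^7_\ep$ we have
\[
P=j^2(1-f)-w^2\,.
\]
The orbit space is therefore the region $\bar\Pi=\{f\ge0,\ P\ge0\}$ of the $(w,f)$ plane, bounded by a line and a parabola. Let $\Pi$ be its interior. Over $\Pi$ we can write
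\begin{equation}
z_i=e^{-i\phi_i}\,g\,\zeta_i\,,\qquad \phi_\pm=\phi_1\pm\phi_2\,,\label{angles}
\end{equation}
where $g\in SU(2)$ and the $\zeta_i\in\R^2\subset\C^2$ are functions on $\Pi$. We take the $\sigma_i$ to be the angular velocity of $g$ in the body frame. In that frame $U$, $V$ and $W$ are plane vectors depending only on $\Pi$, and we choose the $\zeta_i$ so that $U\times W>0$.

We shall use the abbreviations
\begin{equation}
\begin{gathered}
y=w+2\ep f\,,\qquad \Delta=j^2-2\ep w\,,\qquad H=\Delta-j^2f\,,\qquad \Theta=H+\ep^2\,,\\
\kappa=(2f-1)P+2fvw\,,\qquad \nu=2(w-\ep f)\,dy+3\Delta\,df\,.
\end{gathered}\label{abbrev}
\end{equation}
Then $\varrho^2=\Theta+f$, and
\begin{equation}
|W|^2=\Theta\,,\quad V\cdot W=vf\,,\quad |V|^2=f(P+f)\,,\quad V\times W=\varrho\sqrt{fP}\,.\label{gram}
\end{equation}
On $\bar\Pi$ we have $|w|\le j$, and hence
\begin{equation}
\Delta\ge j\,(j-2|\ep|)>0\,,\qquad j^2-\ep w>0\,.\label{positive}
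\end{equation}
The first of these inequalities is the reason for the restriction $3\ep^2<1$.

\subsection{The solution; local analysis}

The solution is
\begin{equation}
\begin{gathered}
D=\sqrt{fP}\,,\qquad t\equiv4\tau=2fH-\alpha\kappa\,,\qquad \theta=\tfrac14(\ep j\,d\phi_++\alpha\,d\phi_-)\,,\\
a=\tfrac14(cV-2yW)\,,\qquad k=(v+2\ep f)\,U+(2f-1)\,\varrho\,W\,,\\
V\cdot Z=-\tfrac14D\,\nu\,,\qquad W\cdot Z=\tfrac12D\,dy\,,\\
8\,V\cdot\eta=-3\alpha\,d(fP)-6\Delta f\,df\,,\qquad 8\,W\cdot\eta=6H\,dy-3cw\,df\,,\\
\beta_3=3B+\beta_0\,,\qquad B=W\cdot\nabla U-\varrho\,dv\,,\qquad \beta_0=\varrho^{-1}(dv+\tfrac12\ep\,df)\,.
\end{gathered}\label{data}
\end{equation}
It defines the 2-form
\begin{equation}
\omega=-d(a\cdot\sigma)+\sigma\cdot\eta+\theta\w\beta_3\label{omega}
\end{equation}
on the part of $S^7_\ep$ over $\Pi$. This is the form in Proposition \ref{reduction}, since $d(a\cdot\sigma)=-\sigma\cdot\nabla a$. Note that $\iota\beta_3=3\,U\times W=3D$.

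We now verify the hypotheses of that proposition. Each reduces to an identity between polynomials of low degree. In the coordinates $(y,f)$,
\begin{gather*}
dw=dy-2\ep\,df\,,\qquad dH=d\Theta=-2\ep\,dy-c\,df\,,\qquad d\kappa=\nu-4f\,df\,,\\
dP=-2w\,dy+(4\ep w-j^2)\,df\,,\qquad dM=-2fw\,dy+(j^2-w^2-2\Delta f)\,df\,,\\
dt=-2(\alpha w+\ep j^2f)\,dy-c\Delta\,df\,.
\end{gather*}
The vector $k$ satisfies
\[
\varrho\,k=(y-\ep)V+(\kappa+2f^2-f)W\,,\qquad V\cdot k=2\varrho f^2w\,,\qquad W\cdot k=\varrho\,\kappa\,.
\]
From these and (\ref{gram}) we find
\begin{gather*}
16|a|^2=c^2f(P+f)-4cfvy+4y^2\Theta\,,\qquad n=\kappa^2+4f^2\big[w^2-j^2(1-f)^2\big]\,,\\
4\,a\times k=D\big[c(\kappa+2f^2-f)+2y(y-\ep)\big]=D\,(1+\Theta-3t)\,,\\
2\,a\cdot k=\varrho\,(cf^2w-y\kappa)\,.
\end{gather*}
Thus $N=\frac14D(1+\Theta)>0$, and $a\cdot k\neq0$ on a dense open subset of $\Pi$. Also $Z_1\w Z_2=(V\cdot Z)\w(W\cdot Z)/(V\times W)$, so (\ref{ZZ}) will give
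\begin{equation}
Z_1\w Z_2=\frac{3D\Delta}{8\varrho}\,dw\w df\neq0\,,\qquad \iota\beta_{123}=\frac{\Delta}{8\varrho}\,dw\w df\,.\label{beta123}
\end{equation}
For any plane vector $X$, we can compute $k\times X$ from
\begin{equation}
D\,k\times X=2f^2w\;W\cdot X-\kappa\;V\cdot X\,.\label{kcross}
\end{equation}

\medskip\noindent$\bullet$
Equation (B) reads $3\,dt=-c\,\nu-4y\,dy$, which agrees with the formula for $dt$.

\medskip\noindent$\bullet$
By (\ref{kcross}), equation (C) reads $dn=8f^2w\,dy+2\kappa\,\nu$. This follows from the formulae for $n$ and $d\kappa$, because $\kappa=w^2-2\ep fw+j^2(1-f)(2f-1)$.

\medskip\noindent$\bullet$
By (\ref{kcross}) and $t+\alpha\kappa=2fH$, equation (D) reads
\[
fw\,(8\,W\cdot\eta)+3\Delta\kappa\,df+3H\,dM=0\,.
\]
The $dy$ terms cancel. The $df$ terms require $\Delta\kappa+H(j^2-w^2-2\Delta f)=cfw^2$, which follows from $\kappa=2f(H+\ep w)-P$ and $H=P+w^2-2\ep w$.

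\medskip\noindent$\bullet$
Since $a\times W=\frac14c\varrho D\neq0$, it suffices to check the scalar products of (A) with $a$ and with $W$. Given (B), the first is
\[
16\,d|a|^2=2\,dt-c\,(8\,V\cdot\eta)+2y\,(8\,W\cdot\eta)\,.
\]
Both sides are equal to
\[
\big[8y(\Theta-\ep y)-4cf(v+y)-2c^2fw\big]dy+\big[c^2(j^2-w^2-2\Delta f+2f)-4cy(2w-\ep)\big]df\,.
\]
The second is $c\varrho\,\beta_3=12\,W\cdot\nabla a+12\,W\cdot\eta-2\,dy$. Here
\[
4\,W\cdot\nabla a=c\,(\varrho\,W\cdot\nabla U-\Theta\,dv+\tfrac12v\,df)-2\Theta\,dy-y\,d\Theta\,,
\]
so the right-hand side is $c\,[3\varrho\,W\cdot\nabla U+(1-3\varrho^2)\,dv+\frac12\ep\,df]$, as required.

\medskip\noindent$\bullet$
With $\cB=(1+\Theta)^2-16|a|^2$, equation (E) becomes
\begin{equation}
2n\,dt-t\,dn=\cB\,dM-M\big[d\cB+4\,dt-4(1+\Theta)\,d\Theta\big]\,.\label{E2}
\end{equation}
It is convenient here to use the coordinates $x=v+\ep f$ and $f$, in which $\Theta=1-2\ep x-\alpha f$ and $P=\Theta-(x-\ep f)^2$. Put $h=1-f-\ep x$. Expanding, we find
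\begin{gather*}
t=\alpha P-2\ep j^2fx\,,\qquad n=P^2+4j^2f^2x^2-4Mh\,,\\
\cB=\cB_0+3cj^2M\,,\qquad \cB_0=4j^2x\,(2\alpha fx-\ep P)+4th\,.
\end{gather*}
The first two of these give
\[
2n\,dt-t\,dn=\cB_0\,dM+4M\Big\{j^2\big[2\ep x\,dP-4\alpha x^2df-(2\alpha fx+\ep P)\,dx\big]+t\,dh-2h\,dt\Big\}\,.
\]
The term $3cj^2M$ drops out of (\ref{E2}), which is therefore equivalent to
\[
j^2\big[2\alpha x\,(f\,dx-x\,df)+\ep\,(x\,dP-2P\,dx)\big]+2t\,dh+(1-h)\,dt=(1+\Theta)\,d\Theta\,.
\]
On the left the quadratic terms cancel, by $j^2+\alpha=2$. What remains is $-(2-2\ep x-\alpha f)(2\ep\,dx+\alpha\,df)$, which is the right-hand side.

\medskip\noindent$\bullet$
For (F) we return to the coordinates $(y,f)$. Inverting the Gram matrix (\ref{gram}) gives
\[
\frac{32\varrho^2P}{D}\,T=6\Delta\,df\otimes\nu_1+(8\,W\cdot\eta)\otimes\nu_2+\frac3f\,dM\otimes\nu_3\,,
\]
where
\begin{align*}
\nu_1&=\Theta\,\nu+2vf\,dy=2\big[\Theta(w-\ep f)+vf\big]dy+3\Delta\Theta\,df\,,\\
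\nu_2&=v\,\nu+2(P+f)\,dy=2\big[H+\ep w+(j^2-\ep w)f\big]dy+3\Delta v\,df\,,\\
\nu_3&=\alpha\,\nu_1+\varrho^2dt=-2\ep f\,(2H+j^2+j^2f)\,dy+\Delta\,(2\Theta-cf)\,df\,.
\end{align*}
The $dy\otimes dy$ coefficient is $12\Delta(1-f)(j^2-\ep w)$, which is positive on $\Pi$ by (\ref{positive}). The two off-diagonal coefficients agree if and only if
\begin{multline*}
\Delta\,(4\Theta w-2\ep\Theta f+2vf-3Hv-cfw)\\
=\ep\,(j^2-w^2-2\Delta f)(2H+j^2+j^2f)+cw\big[H+\ep w+(j^2-\ep w)f\big]\,.
\end{multline*}
Expanded in powers of $f$, both sides are
\[
\Delta\big[\Delta(w+3\ep)+4\ep^2w+\ep\,(6\ep w-7j^2)f+2\ep j^2f^2\big]\,.
\]

This completes the verification. Let $\xi$ be the vector field
\begin{equation}
\xi=(\alpha-\ep j)\,\frac{\partial}{\partial\phi_1}+(\alpha+\ep j)\,\frac{\partial}{\partial\phi_2}\,,\label{xi}
\end{equation}
which is annihilated by $\theta$. Its coefficients are positive, because $\alpha^2-\ep^2j^2=c$, so it has no zeros on $S^7_\ep$. We have shown

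\begin{prop}\label{local}
On a dense open subset of $S^7_\ep$, the 2-form (\ref{omega}) is basic for $\xi$, and it induces a nearly K\"ahler structure on the local orbit spaces of $\xi$.
\end{prop}

\subsection{The globally-defined solution}

We must now show that $\omega$ extends over the loci $f=0$ and $P=0$. We shall do so by writing it in terms of forms that are visibly smooth on $\C^4$. The argument also covers the corners $f=P=0$, where $z_1$ or $z_2$ vanishes.

Identify $\R^2$ with $\C$, so that $u_i=\zeta_i^2$ and $V=4(\zeta_1\cdot\zeta_2)\,\zeta_1\zeta_2$ in the body frame. Differentiating (\ref{angles}) gives
\[
e^{i\phi_i}g^{-1}dz_i=\big(d\zeta_i+\tfrac12\sigma_3J\zeta_i\big)-i\big(\zeta_i\,d\phi_i+\tfrac12\sigma\bar\zeta_i\big)\,.
\]
Here each bracket is regarded as a vector in $\R^2$, and $\sigma\bar\zeta_i$ is a product of complex numbers. In particular $-2\,{\rm Im}\langle z_i,dz_i\rangle=u_i\cdot\sigma+2|z_i|^2d\phi_i$. Hence
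\[
\cU=U\cdot\sigma+\varrho\,d\phi_++v\,d\phi_-\,,\qquad \cW=W\cdot\sigma+v\,d\phi_++\varrho\,d\phi_-
\]
are smooth. Next put $m=\langle z_1,z_2\rangle$ and $\mu=\langle z_1,dz_2\rangle-\langle dz_1,z_2\rangle$. The same formula gives
\[
4\,{\rm Im}(\bar m\,dm)=f\,d\phi_-\,,\qquad 4\,\bar m\mu=B-i\cS\,,\qquad \cS=V\cdot\sigma+f\,d\phi_+\,.
\]
So $f\,d\phi_-$ and $\cS$ are smooth, and so is
\[
\Omega=4\,{\rm Im}(\mu\w d\bar m)=d\phi_-\w B+\frac{df}{2f}\w\cS\,.
\]
The map $z_2\mapsto J\bar z_2$ commutes with $SU(2)$. It exchanges $U$ with $W$, $f$ with $P$, and $\phi_+$ with $\phi_-$. Applying it, we see that $P\,d\phi_+$ and
\[
\Omega'=d\phi_+\w B'+\frac{dP}{2P}\w\cS'
\]
are smooth too, where
\[
V'=\varrho W-vU\,,\qquad \cS'=V'\cdot\sigma+P\,d\phi_-\,,\qquad B'=U\cdot\nabla W-\varrho\,dv\,.
\]
We note that $B+B'=v\,d\varrho-\varrho\,dv$, that $V\cdot V'=0$, and that $W\cdot V'=\varrho P$.

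The 1-form $\eta$ has poles on the boundary of $\Pi$. We separate them by defining $\eta_U$ and $\eta_W$ through
\begin{equation}
\eta+\frac{3\alpha}{8}\,V\,\frac{df}{f}-\frac{3\ep j}{8}\,V'\,\frac{dP}{P}=U\,\eta_U+W\,\eta_W\,,\label{etatilde}
\end{equation}
and we put $\eta_+=\varrho\,\eta_U+v\,\eta_W$ and $\eta_-=v\,\eta_U+\varrho\,\eta_W$. The scalar products of the right-hand side with $V$ and $W$ are $f\eta_+$ and $v\eta_++P\eta_W$. On the left we may write
\[
8\,W\cdot\eta=6P\,dy-6\Delta v\,df+3(2\ep-w)\,dP\,.
\]
Using $(j^2-\ep w)^2-j^2\varrho^2=-\ep^2P$, we obtain
\[
8\eta_+=-3\alpha\,dP+(3\alpha-6\Delta)\,df\,,\qquad 8\eta_W=6\,dy-\frac{3\ep^3\,dP}{j^2-\ep w+j\varrho}\,.
\]
Since $\varrho>0$ on $\bar\Pi$, the forms $\eta_U$, $\eta_W$ and $\eta_\pm$ are all smooth on a neighbourhood of $\bar\Pi$ in the plane.

Substituting these definitions in (\ref{omega}) gives
\begin{multline}
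\omega=-\tfrac14\,d(c\,\cS-2y\,\cW)+\tfrac34\alpha\,\Omega-\tfrac34\ep j\,\Omega'+\cU\w\eta_U+\cW\w\eta_W\\
+d\phi_+\w C_++d\phi_-\w C_-\,,\label{smooth}
\end{multline}
where $C_\pm$ are the following smooth 1-forms near $\bar\Pi$:
\begin{align*}
8C_+&=2\ep j\,(\beta_0+3v\,d\varrho-3\varrho\,dv)-2\,d(cf-2yv)+3\alpha\,df-8\eta_+\,,\\
8C_-&=2\alpha\,\beta_0+4\,d(y\varrho)-3\ep j\,dP-8\eta_-\,.
\end{align*}
The first line of (\ref{smooth}) is smooth on $S^7_\ep$. To deal with the second, we restrict $C_\pm$ to the two edges of $\bar\Pi$.

Along $P=0$ we have $j\varrho=j^2-\ep w$ and $df=-2w\,dw/j^2$. Hence $\beta_0=dw/j$ and $v\,d\varrho-\varrho\,dv=-dw/j$, and
\[
8C_+=-4\ep\,dw+4\,d(yv)+(6\Delta-2c)\,df=4(j^2-\ep w)\Big(\frac{2w\,dw}{j^2}+df\Big)=0\,.
\]
Along $f=0$ we have $y=w$, $\varrho^2=\Delta+\ep^2$ and $\varrho\,\beta_0=dw$. Also $\varrho\,\eta_-=v\eta_++P\eta_W$ there, so $8\varrho\,\eta_-=6\Delta\,dw-3\ep j\varrho\,dP$ by (\ref{etatilde}). Hence
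\[
8\varrho\,C_-=(2\alpha+4\varrho^2-4\ep w-6\Delta)\,dw=0\,.
\]
Both $(w,P)$ and $(w,f)$ are coordinates on the plane. So $C_+$ is a combination of $P\,dw$ and $dP$ with smooth coefficients, and $C_-$ is a combination of $f\,dw$ and $df$. Since $P\,d\phi_+$, $f\,d\phi_-$ and their differentials are smooth, so is the second line of (\ref{smooth}). Thus $\omega$ is smooth on all of $S^7_\ep$.

It remains to check that $\omega$ does not degenerate. By (\ref{beta123}),
\begin{equation}
\tfrac16\,\omega^3=\frac{\Delta}{8\varrho}\;\sigma_1\w\sigma_2\w\sigma_3\w\theta\w dw\w df\,.\label{vol}
\end{equation}
The Hopf map $(v,\,2\langle z_1,z_2\rangle,\,2\det(z_1,z_2))$ makes $\C^4\setminus0$ a principal $SU(2)$ bundle over $\R^5\setminus0$. The Euclidean volume form of $\R^5$ is a constant multiple of $dv\w df\w d\phi_-\w dP\w d\phi_+$. The hypersurface $S^7_\ep$ is a regular level set of $P+v^2+2\ep v+j^2f$. It follows that
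\[
\sigma_1\w\sigma_2\w\sigma_3\w d\phi_+\w d\phi_-\w dw\w df
\]
extends to a nowhere-vanishing smooth 7-form on $S^7_\ep$. The form (\ref{vol}) is its contraction with $\xi$, multiplied by $\Delta/\varrho$ and a non-zero constant. By (\ref{positive}), $\omega$ is non-degenerate transverse to $\xi$ at every point.

The rest of the structure now extends automatically. We use the following result of Hitchin \cite{hitchin}. A 3-form $\psi$ on an oriented 6-dimensional vector space has a quartic invariant $\lambda(\psi)$, with values in the square of the line of 6-forms. If $\lambda(\psi)<0$, then $\psi$ is the real part of a complex volume form for a complex structure inducing the given orientation, and both depend smoothly on $\psi$.

Take a local slice to $\xi$, oriented by $\omega^3$, and put $\psi_+=\frac13d\omega$. On the dense set of Proposition \ref{local}, $\lambda(\psi_+)$ is a fixed negative multiple of $(\omega^3)^2$. By continuity this holds everywhere. So the almost complex structure, the form $\psi_-$ and the metric extend smoothly. The metric is semi-definite by continuity, and it is non-degenerate because $\omega$ is. The algebraic relations of an $SU(3)$-structure and the equations (\ref{nk}) also persist by continuity. This proves

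\begin{prop}\label{global}
For every $\ep$ with $3\ep^2<1$, the form (\ref{omega}) extends smoothly to $S^7_\ep$. It defines a nearly K\"ahler structure transverse to $\xi$ at every point, invariant under $SU(2)\times U(1)^2$.
\end{prop}

When $\ep=0$, formula (\ref{omega}) reduces to $\omega=\frac12d\,\cU-\frac34P^{-1}\cS'\w B'$. The first term is a multiple of the Fubini--Study form of $\CP^3$, and the second is a multiple of the area form of the twistor fibres. This is the homogeneous structure underlying (\ref{squashed}).

\section{Holonomy and volume}

Given $p$ and $q$, define $\ep$ by (\ref{eppq}). Explicitly, $\ep$ has the sign of $\delta=(q-p)/(q+p)$, and
\begin{equation}
\ep^2=\frac{2\delta^2}{1+2\delta^2+\sqrt{1+8\delta^2}}\,.\label{epsq}
\end{equation}
Then $\xi$ is proportional to $p\,\partial/\partial\phi_1+q\,\partial/\partial\phi_2$, which generates the identity component of $\Gamma_{p,q}$. By Proposition \ref{global} we obtain a nearly K\"ahler structure on the compact orbifold $\Sigma_{p,q}$.

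The group $\Gamma_{p,q}$ acts freely where $z_1$ and $z_2$ are both non-zero. The stabiliser is $\Z_p$ over the 2-sphere $z_2=0$, and $\Z_q$ over the 2-sphere $z_1=0$. Each stabiliser is a subgroup of $SU(3)$ that fixes the tangent plane of its sphere and acts freely on the non-zero normal vectors. The singularities are therefore of types $A_{p-1}$ and $A_{q-1}$.

The cone over $\Sigma_{p,q}$ has holonomy contained in $G_2$. To show that equality holds, we may pass to a finite cover and assume that $p$ and $q$ are coprime. The set where $z_1\neq0$ and $z_2\neq0$ is then a circle quotient of $S^3\times S^3\times\R$, so it is simply connected. On a simply-connected manifold, a torsion-free $G_2$-structure with no non-zero parallel 1-form has holonomy exactly $G_2$ \cite{bryant}.

Suppose that there were such a 1-form on the cone over this set. In orbifold charts it extends by parallel transport across the two omitted loci, which have codimension four. Its radial component is a function $u\not\equiv0$ on $\Sigma_{p,q}$ with ${\rm Hess}\,u=-u\,ds_6^2$. As in Obata's theorem \cite{obata}, in geodesic polar coordinates about a maximum point of $|u|$ this equation forces the metric to be that of the unit sphere. Einstein metrics are real-analytic \cite{detkaz}, so the curvature would be constant everywhere. By Bochner's formula there would be no non-zero harmonic 2-form. This contradicts $b_2(\WCP^3_{p,p,q,q})=1$.

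The volume follows from (\ref{vol}). The integral of $\sigma_1\w\sigma_2\w\sigma_3$ over $SO(3)$ is $8\pi^2$. Since
\[
\theta=\frac{\alpha}{2(p+q)}\,(q\,d\phi_1-p\,d\phi_2)\,,
\]
the period of $\theta$ on $U(1)^2/\Gamma_{p,q}$ is $\pi\alpha/(p+q)$. Integrating first over $f$, we find for $\ep\neq0$ that
\[
\int_\Pi\frac{\Delta}{\varrho}\,dw\,df=\frac2{\ep^2}\int_{-j}^{j}\Delta\Big(\sqrt{\Delta+\ep^2}-j+\frac{\ep w}{j}\Big)dw=\frac43+\frac45\,\ep^2\,,
\]
and the result extends to $\ep=0$ by continuity. Collecting our results, we arrive at

\begin{thm}\label{main}
Let $p$ and $q$ be any positive integers, and let $\ep$ be given by (\ref{eppq}). The 2-form defined by (\ref{data}) and (\ref{omega}) is the fundamental form of a nearly K\"ahler structure on the compact orbifold $\Sigma_{p,q}$, which is $\WCP^3_{p,p,q,q}$ when $p$ and $q$ are coprime. The structure is invariant under a cohomogeneity two action of $SU(2)\times U(1)$, and
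\begin{equation}
{\rm Vol}(\Sigma_{p,q})=\frac{4\pi^3\,(1-\ep^2)(5+3\ep^2)}{15\,(p+q)}\,.\label{volume}
\end{equation}
The cone $dr^2+r^2ds_6^2$ over $\Sigma_{p,q}$ has holonomy exactly $G_2$. Away from its apex it is smooth, except for singularities of types $A_{p-1}$ and $A_{q-1}$ along two 3-dimensional cones that meet only at the apex. In particular, the conjecture of Acharya and Witten holds for all $p$ and $q$.
\end{thm}

The two ends of the family provide checks on (\ref{volume}). For $p=q=1$ it gives $2\pi^3/3$, the volume of the base of (\ref{squashed}). As $q/p\to\infty$ we have $\ep^2\to\frac13$, and $q\,{\rm Vol}(\Sigma_{p,q})$ tends to $16\pi^3/15$, the volume of the unit $S^6$. This is what one expects when the smaller stack of branes becomes a probe in the flat orbifold $\R^3\times\C^2/\Z_q$.

\end{document}
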